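# The exact growth of torsion in the first homology of congruence quaternionic hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an exact formula for the order of the first homology group along congruence towers of lattices in $\mathrm{Sp}(n,1)$, $n\ge 2$. For lattices defined by Hamilton's quaternions over a totally real field, it shows that the logarithm of the torsion has order of magnitude $\mathrm{vol}^{1/(2n+3)}$. Thus torsion in deficiency zero can grow at a rate strictly between polynomial and exponential, even for closed manifolds and trivial coefficients. The exponent comes from the Weil representation modulo $2$.

## 1. Introduction

Let $G$ be a semisimple group over $\mathbb Q$. Its deficiency $\delta$ is the difference between the rank of $G(\mathbb R)$ and that of a maximal compact subgroup. Bergeron and Venkatesh [BV] conjecture that torsion in the homology of congruence subgroups grows exponentially with the volume if $\delta=1$, and subexponentially otherwise. They do not predict the true rate when $\delta\neq1$. This question is raised in [AGMY] and motivates Berland's work [Be1, Be2] on error terms for analytic torsion. We answer it for the first homology of a family of deficiency zero.

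### Torsion outside deficiency one

The congruence subgroup property gives a polynomial bound for the order of $H_1$; see [BV, §8]. Abért, Bergeron, Frączyk and Gaboriau [ABFG] prove subexponential growth in degrees below the rational rank. Slutsky [Sl] proves it for $H_1$ in real rank at least two, including the cocompact case. These are upper bounds, and they do not apply in real rank one. We know of no earlier congruence tower of closed locally symmetric manifolds for which an intermediate growth rate has been determined.

### Quaternionic hyperbolic manifolds

Fix $n\ge2$ and put $m=n+1$. Let $F$ be a totally real field and $D$ a totally definite quaternion algebra over $F$. Let $V$ be a right $D$-vector space of dimension $m$ with a Hermitian form $\langle\cdot,\cdot\rangle$, linear in the second variable. We assume that the form has signature $(n,1)$ at one real place $\iota$ and is positive definite at the others. Let $G$ be its isometry group, so $\dim G=m(2m+1)$.

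Up to commensurability, every lattice in $\mathrm{Sp}(n,1)$ is an arithmetic subgroup of such a $G$. It is cocompact exactly when $F\ne\mathbb Q$. Its first homology is finite, by property (T).

A prime $\mathfrak q$ of $F$ above $p$ is *good* if $p$ is odd and unramified in $F$, and $D$ splits at all primes above $p$. Let $\Gamma=G(F)\cap K$ with $K\subset G(\mathbb A_f)$ compact and open. A good prime is *good for $\Gamma$* if $K=\mathrm{Sp}_{2m}(\mathcal O_{\mathfrak q})\times K^{\mathfrak q}$. This excludes finitely many primes. For a product $\mathfrak n$ of such primes, $\Gamma(\mathfrak n)$ is the principal congruence subgroup and $X(\mathfrak n)$ is the corresponding quotient of quaternionic hyperbolic space.

### Results

**Theorem 1.1.** *Let $\Gamma$ be a congruence subgroup of $G(F)$, and let $\mathfrak q$ be good for $\Gamma$, of norm $q$.*

*(a) There are a constant $c>0$ and integers $\mu_r\ge0$, depending only on the parity of $r$, such that for all $r\geq1$*
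$$|H_1(\Gamma(\mathfrak q^r),\mathbb Z)|=c\cdot q^{r\dim G}\cdot 2^{(\mu_rq^{mr}+\mu_{r-1}q^{m(r-1)})/2}.$$

*(b) Let $D=(-1,-1)_F$. There is a congruence subgroup $\Gamma_0$, independent of $\mathfrak q$, such that $\mu_0+\mu_1>0$ whenever $\Gamma\subset\Gamma_0$. In this case*
$$\log|H_1(\Gamma(\mathfrak q^r),\mathbb Z)|\asymp \mathrm{vol}(X(\mathfrak q^r))^{\frac1{2n+3}}\qquad\text{as } r\to\infty .$$

For general levels we obtain the degree one case of the Bergeron–Venkatesh conjecture, with trivial coefficients and a power saving.

**Theorem 1.2.** *For every $D$ and $\Gamma$, and all products $\mathfrak n$ of primes good for $\Gamma$,*
$$\log|H_1(\Gamma(\mathfrak n),\mathbb Z)|=O\big(\mathrm{vol}(X(\mathfrak n))^{1-\frac n{4n+6}}\big).$$

*Remark 1.3.* We do not compute $\mu_0$ and $\mu_1$, and we do not treat higher degrees. Two steps of the proof, Corollary 5.4 and Proposition 6.1, concern the congruence kernel of $G$. See [Lu] for background on the congruence subgroup problem for these groups.

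The first cohomology of the tower is a representation of $\mathrm{Sp}_{2m}(F_{\mathfrak q})$. We show that it has rank at most one in the sense of Howe [Ho], and we count the fixed vectors of all such representations exactly.

The rank bound comes from the Picard modular surfaces inside our manifolds, whose cohomology we study along the lines of Harris–Taylor [HT] and Boyer [Bo1, Bo2]. The passage from these surfaces to $G$ adapts Kneser's method for spin groups [Kn]. Restriction to subgroups was used for first Betti numbers by Raghunathan and Venkataramana [RV]. For part (b) we use the dictionary between quaternion Hermitian forms and line bundles on superspecial abelian varieties, as in [IKO], but for an indefinite form.

### Organization of the paper

Section 2 fixes notation. Section 3 contains the local representation theory, including the exact count. Section 4 treats Picard modular surfaces, and Section 5 transfers the result to $G$. Section 6 constructs the classes needed for part (b). The theorems are proved in Section 7.

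## 2. Preliminaries

Fix a good prime $\mathfrak q\mid p$ and a prime $\ell\ne p$. Put $k=F_{\mathfrak q}$, with ring of integers $\mathfrak o$ and uniformizer $\varpi$. Let $R=W(\overline{\mathbb F}_\ell)$ and $\Lambda=R[1/\ell]/R$. The ring $R$ contains $1/p$ and all $p$-power roots of unity.

### Characters of congruence subgroups

Let $H$ be a simply connected almost simple $F$-group with $H(F\otimes\mathbb R)$ noncompact. For a torsion abelian group $B$, put
$$\Pi(H,B)=\varinjlim_{\Delta}\mathrm{Hom}(\Delta,B),$$
where $\Delta$ runs over the congruence subgroups of $H(F)$. By strong approximation, conjugation by $H(F)$ extends to a smooth action of $H(\mathbb A_f)$.

Write $\Pi(H)=\Pi(H,\Lambda)$. If we fix the level $K^{\mathfrak q}$ away from $\mathfrak q$ and shrink only the level at $\mathfrak q$, we obtain a smooth $R[H(k)]$-module $\Pi(H;K^{\mathfrak q})$. Restriction to subgroups is equivariant. We use two further facts.

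**(P1)** The group $H(k)$ acts trivially on the kernel of $\Pi(H;K^{\mathfrak q})\to\Pi(H)$. Indeed, the kernel consists of the continuous characters of $K^{\mathfrak q}$.

**(P2)** If $K_{\mathfrak q}\subset H(k)$ is open and pro-$p$, then
$$\Pi(H;K^{\mathfrak q})^{K_{\mathfrak q}}=\mathrm{Hom}(H(F)\cap K_{\mathfrak q}K^{\mathfrak q},\Lambda).$$
This follows from inflation and restriction, since $\ell\ne p$.

### The congruence kernel

Let $\widehat G$ be the completion of $G(F)$ with respect to all arithmetic subgroups, and put $\mathcal C=\ker(\widehat G\to G(\mathbb A_f))$. Then $\Pi(G,\mathbb Q/\mathbb Z)$ is the group of continuous characters of $\mathcal C$.

Let $\mathfrak p$ be a prime at which $D$ splits. We need two known results.

* The universal topological central extension of $G(F_{\mathfrak p})$ has kernel $\mu(F_{\mathfrak p})$. This is due to Moore and Matsumoto; see [PR2, §4].
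* For $S=\{v\mid\infty\}\cup\{\mathfrak p\}$, every $S$-arithmetic subgroup of $G(F)$ is a congruence subgroup. The $S$-congruence kernel is central because $G$ has type $C_m$ and $S$-rank at least two [PlR, Theorems 9.23, 9.24]. It is then trivial by the computation of the metaplectic kernel [PR1]; see [PR2, Theorems 2, 3].

**Lemma 2.1.** *The $G(F_{\mathfrak p})$-invariants in $\Pi(G,\mathbb Q/\mathbb Z)$ form a group of order at most $2$, on which $G(\mathbb A_f)$ acts trivially.*

*Proof.* The invariants are stable under $G(\mathbb A_f)$. Their dual $B$ is therefore the kernel of an extension $\widetilde G\to G(\mathbb A_f)$ which is a quotient of $\widehat G$.

Over $G(F_{\mathfrak p})$ this extension is central. Let $P\subset\widetilde G$ be the image of the universal central extension of $G(F_{\mathfrak p})$. It is closed, and it is normal because it is the commutator subgroup of the preimage of $G(F_{\mathfrak p})$.

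The group $G(F)$ is dense in $\widetilde G/P$, and it meets each compact open subgroup in an $S$-arithmetic group. By the second result above, $\widetilde G/P=G(\mathbb A_f^{\mathfrak p})$. Thus $B\subset P$, and $B$ is a quotient of $\mu(F_{\mathfrak p})$.

As $G$ is isotropic at every finite place, $G(\mathbb A_f)$ has no proper open subgroup of finite index. So it acts trivially on $B$. The argument now applies to $B$ with any other split prime $\mathfrak p'$. The greatest common divisor of the orders of the groups $\mu(F_{\mathfrak p'})$ is $|\mu(F)|=2$. ∎

### Smooth representations

A smooth $R$-linear representation $\pi$ of a group $U\cong k^d$ is the module of compactly supported sections of a sheaf on the dual of $U$. The stalk at $\beta$ is the module $\pi_{U,\beta}$ of twisted coinvariants, and taking stalks is exact. If a group normalizing $U$ also acts, the sections over a closed orbit form a quotient of $\pi$, compactly induced from a stalk. The proofs in [BZ] apply over $R$, since they only use Fourier analysis on finite $p$-groups.

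## 3. Small representations of the symplectic group

Let $\mathsf G=\mathrm{Sp}_{2m}(k)$, $m\ge3$, with roots $\pm\epsilon_i\pm\epsilon_j$ and $\pm2\epsilon_i$. Let $K_r\subset K_0=\mathrm{Sp}_{2m}(\mathfrak o)$ be the principal congruence subgroups. Let $LU$ be the Siegel parabolic, with $L=\mathrm{GL}_m(k)$. We identify the characters of $U$ with symmetric matrices, so that the integral matrices are those trivial on $U\cap K_0$.

**Definition 3.1.** A smooth $R[\mathsf G]$-module $\pi$ is *small* if $\pi_{U,\beta}=0$ for all $\beta$ of rank at least $2$.

### A criterion

Fix a nontrivial character $\psi_0$ of $\mathfrak o/\varpi$. For $s\ge1$, let $I_s\subset\mathrm{SL}_3(\mathfrak o)$ be the principal congruence subgroup of level $\varpi^s$. Let $e_s$ be the idempotent attached to its character
$$\chi_s(1+\varpi^sX)=\psi_0(X_{12}+X_{23}).$$
We embed $\mathrm{SL}_3(k)$ in $L$ using the first three coordinates.

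**Lemma 3.2.** *If $e_s\pi=0$ for all $s$, then $\pi$ is small.*

*Proof.* Let $N\subset\mathrm{SL}_3(k)$ be the upper unitriangular group, with root groups $N_{12},N_{23},N_{13}$. Extend $\psi_0$ to $k$ and put $\chi(x)=\psi_0(x_{12}+x_{23})$.

We first show that $\pi_{N,\chi}=0$, following Rodier [Ro]. Conjugate $(I_s,\chi_s)$ by $\mathrm{diag}(\varpi^{-s},1,\varpi^s)$. The result is the product of a subgroup of $N$, carrying the character $\chi$, and a lower triangular group, carrying the trivial character. For large $s$ the latter fixes a given vector. The $\chi$-average of that vector over the former therefore vanishes, as required.

Now suppose that $\pi$ is not small. Let $U_2\subset U$ be generated by the root groups of $2\epsilon_1$, $\epsilon_1+\epsilon_2$ and $2\epsilon_2$. After conjugating by $L$, we have $\pi_{U_2,\beta}\ne0$ for a nondegenerate binary form $\beta$.

The group $U_2N_{13}N_{23}$ is abelian. The root groups of $\epsilon_1+\epsilon_3$ and $\epsilon_2+\epsilon_3$ normalize it. They permute the extensions of $\beta$ transitively, because $\beta$ is nondegenerate. Hence $\pi'=\pi_{N_{13}N_{23},\chi}$ has nonzero stalk at $\beta$.

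The group $N_{12}$ acts on $\pi'$. Its orbit through $\beta$ is closed, and it is free since $\mathrm O(\beta)$ has no nontrivial unipotent elements. So $\pi'$ has a quotient compactly induced from the trivial subgroup of $N_{12}$. This gives $\pi_{N,\chi}\neq0$, a contradiction. ∎

### The Weil representation

For $1\le l\le m$, let $Z_l$ be the root group of $2\epsilon_l$. Let $\mathsf H_l$ be the Heisenberg group generated by $Z_l$ and the root groups of $\epsilon_l\pm\epsilon_j$. Let $\mathsf G_l\cong\mathrm{Sp}_{2m-2}(k)$ be the subgroup omitting the index $l$. We drop the index when $l=1$.

A nontrivial character $\psi$ of $Z$ corresponds to some $a\in k^\times$. Its extensions of rank one to $U$ are
$$\beta_t=a\,(1,t)^{T}(1,t),\qquad t\in k^{m-1}.$$
Let $\mathcal S=C_c^\infty(k^{m-1},R)$ be the Schrödinger model of the Heisenberg–Weil representation with central character $\psi$ [MVW, Chapter 2]. The group $U$ acts on the value at $t$ by $\beta_t$. The metaplectic cover of $\mathsf G$'s subgroup $\mathsf G_1$ acts on $\mathcal S$, and its kernel acts by $\pm1$. This cover is generated by the conjugates of the canonical lift of $U\cap \mathsf G_1$. All these operators are defined over $\mathbb Z[1/p,\mu_{p^\infty}]$, and so over $R$.

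The Stone–von Neumann theorem also holds over $R$. By finite Fourier analysis, the $\psi$-twisted Hecke algebra of $\mathsf H$ is a union of full matrix algebras on the invariants of lattices in $\mathcal S$. Thus
$$\pi_{Z,\psi}=\mathcal S\otimes_RJ(\psi),\qquad J(\psi)=\mathrm{Hom}_{\mathsf H}(\mathcal S,\pi_{Z,\psi}).\tag{3.1}$$
Conjugation by the diagonal torus shows that $J(\psi)$ depends only on the square class of $a$.

**Lemma 3.3.** *Let $\pi$ be small. Then the metaplectic cover of $\mathsf G_1$ acts trivially on $J(\psi)$, and $2J(\psi)=0$. The group $\mathsf G$ acts trivially on $2\pi$. It acts trivially on $\pi$ if and only if all $J(\psi)$ vanish.*

*Proof.* Regard $\pi_{Z,\psi}$ as a sheaf in the variable $t$, using $U\cap\mathsf H$. By smallness, $U$ acts on the stalk at $t$ by $\beta_t$, just as it does for $\mathcal S$. Hence $U\cap\mathsf G_1$ acts trivially on $J(\psi)$. So does the whole metaplectic group, whose kernel acts by $\pm1$. Therefore $2J(\psi)=0$.

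If all stalks of a $\mathsf G$-module at nontrivial characters of $Z$ vanish, then $Z$ acts trivially, and so does $\mathsf G$. This gives the last two assertions. ∎

Evaluation at $t$ now identifies $\pi_{U,\beta_t}$ with $J(\psi)$. We also note:

$$\textit{Every pro-}p\textit{ subgroup of the stabilizer of }\beta_t\textit{ in }L\textit{ acts trivially on }\pi_{U,\beta_t}.\tag{3.2}$$

To see this, take $t=0$. The stabilizer is $\{\pm1\}\times(\mathrm{GL}_{m-1}(k)\ltimes k^{m-1})$. By Lemma 3.3, $\mathrm{GL}_{m-1}(k)$ acts through the scalars of the Schrödinger model. These are trivial on $\mathrm{SL}_{m-1}(k)$ and on pro-$p$ subgroups. Finally, $k^{m-1}$ lies in the normal closure of $\mathrm{SL}_{m-1}(k)$.

### Counting fixed vectors

Write $\operatorname{len}$ for length over $R$. Let $\mu_r$ be the sum of $\operatorname{len}J(\psi)$ over the two square classes of $a$ whose valuation is congruent to $r$ modulo $2$.

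**Proposition 3.4.** *Let $\pi$ be small, and suppose that $\pi^{K_r}$ has finite length for all $r\ge1$. Then $\mu_0$ and $\mu_1$ are finite, and*
$$\operatorname{len}\pi^{K_r}-\tfrac12\big(\mu_rq^{mr}+\mu_{r-1}q^{m(r-1)}\big)$$
*is independent of $r\ge1$.*

*Proof.* Let $r\ge2$, and let $\psi$ have conductor $r$, that is, $|a|=q^r$. Then $\mathcal S_r=\mathcal S^{\mathsf H\cap K_r}$ is the module of functions on $(\mathfrak o/\varpi^r)^{m-1}$. The group algebra of $\mathsf H\cap K_0$ maps onto $\mathrm{End}(\mathcal S_r)$, and the canonical lift of $\mathsf G_1\cap K_r$ acts trivially on $\mathcal S_r$.

Let $\pi^{K_r}[\psi]$ be the part of $\pi^{K_r}$ on which $Z\cap K_0$ acts by $\psi$.

*Step 1: the natural map $\pi^{K_r}[\psi]\to\mathcal S_r\otimes J(\psi)$ is bijective.*

As a section on the dual of $Z$, a vector in the source is supported on $a(1+\varpi^r\mathfrak o)$. This set is one orbit of the diagonal part of $K_r$. So the section is determined by its value at $\psi$, and the map is injective.

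The image is stable under $\mathsf H\cap K_0$, so it has the form $\mathcal S_r\otimes J'$. Put $\beta=\beta_t$ with $t=(1,\dots,1)$. It suffices to show that $\pi^{K_r}[\psi]$ maps onto $\pi_{U,\beta}$.

The orbit of $\beta$ under $L\cap K_r$ is compact and open in the set of matrices of rank at most one. By (3.2), any element of $\pi_{U,\beta}$ extends to an $(L\cap K_r)$-invariant section $v\in\pi$ supported on this orbit. All points of the orbit agree with $\beta$ on $U\cap K_0$. Hence $Z\cap K_0$ acts on $v$ by $\psi$, and $v$ is fixed by $U\cap K_r$. In particular it is fixed by every $\mathsf H_l\cap K_r$.

Fix $l$. Since the $l$-th diagonal entry of $\beta$ is $a$, every character $\psi'$ of $Z_l$ in the support of $v$ has conductor $r$. By (3.1) for the index $l$, the image of $v$ in $\pi_{Z_l,\psi'}$ lies in $\mathcal S_r\otimes J(\psi')$. It is therefore fixed by $\mathsf G_l\cap K_r$. As $\mathsf G_l$ commutes with $Z_l$, the vector $v$ itself is fixed by $\mathsf G_l\cap K_r$.

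Because $m\ge3$, each root group of the radical opposite to $U$ lies in some $\mathsf G_l$. Thus $v\in\pi^{K_r}$.

*Step 2: every character of $K_{r-1}/K_r$ occurring in $\pi^{K_r}$ has rank at most one.*

These characters are quadratic forms $\xi$ on the symplectic space $(\mathbb F_q^{2m},\omega)$. By smallness and conjugation by $K_0$, the restriction of $\xi$ to every Lagrangian has rank at most one.

Let $b$ be the bilinear form of $\xi$, and suppose $\xi(x)\ne0$. Then $\xi-b(x,\cdot)^2/\xi(x)$ vanishes on the hyperplane $\omega(x,\cdot)=0$. It is thus the product of $\omega(x,\cdot)$ and a linear form. So $\xi$ has rank at most $3$.

If the rank were at least $2$, the radical of $\xi$ would lie in the kernel of $\omega(x,\cdot)$ for every such $x$. These $x$ span the space, so the radical would be zero. This contradicts $2m>3$.

*Step 3: the count.*

Each of the two square classes accounts for $\frac12(q^r-q^{r-1})$ characters of $Z\cap K_0$ of conductor $r$. By Step 1, the nontrivial eigenspaces of $Z\cap K_{r-1}$ in $\pi^{K_r}$ have total length
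$$\tfrac12(q^r-q^{r-1})\,q^{r(m-1)}\mu_r.$$
Among the rank one forms in a $K_0$-orbit, the proportion nontrivial on $Z\cap K_{r-1}$ is $(1-q^{-1})/(1-q^{-2m})$. By Step 2,
$$\operatorname{len}\pi^{K_r}-\operatorname{len}\pi^{K_{r-1}}=\tfrac12\mu_r\big(q^{mr}-q^{m(r-2)}\big).$$
This is equivalent to the assertion. ∎

## 4. A vanishing theorem for Picard modular surfaces

Let $E/F$ be a CM extension in which all primes above $p$ split. Let $W$ be a Hermitian $E$-space of signature $(2,1)$ at $\iota$, definite at the other real places. Put $H=\mathrm{SU}(W)$. Identify $H(k)$ with $\mathrm{SL}_3(k)$ using any basis of $W_w$, for either prime $w\mid\mathfrak q$ of $E$.

**Proposition 4.1.** *For all $s\geq 1$ and all $K^{\mathfrak q}\subset H(\mathbb A_f^{\mathfrak q})$, we have $e_s\Pi(H;K^{\mathfrak q})=0$.*

**Lemma 4.2.** *The idempotent $e_s$ kills every vector fixed by the stabilizer in $\mathrm{SL}_3(\mathfrak o)$ of a primitive vector or covector.*

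*Proof.* The stabilizer is a smooth group scheme. Its intersection with $I_s$ therefore maps onto its Lie algebra in $I_s/I_{s+1}$. Under the trace pairing, the annihilator of this Lie algebra consists of sums of a scalar and a matrix of rank at most one. The character $\chi_s$ is given by a nilpotent matrix of rank two, which is not such a sum. So $\chi_s$ is nontrivial on the intersection. ∎

### Lubin–Tate spaces

Let $\mathcal M_{h,r}$ be the geometric generic fibre of the deformation space of the one-dimensional formal $\mathfrak o$-module of height $h$, with Drinfeld level $\varpi^r$. We use three results.

**(L1)** The group $\mathrm{SL}_h(\mathfrak o)$ acts trivially on $\pi_0(\mathcal M_{h,r})$ [St].

**(L2)** As a representation of $\mathrm{SL}_3(\mathfrak o)$, every constituent of $H^1(\mathcal M_{3,r},\overline{\mathbb Q}_\ell)$ occurs in the locally constant functions on $\mathbb P^2(k)$ or on the dual plane. This is the case of height three and degree one of [Bo1, Théorème 2.3.5].

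**(L3)** The groups $H^i(\mathcal M_{h,r},\mathbb Z_\ell)$ are torsion free for every $\ell\neq p$ [Bo2].

By (L2) and Lemma 4.2, $e_s$ kills the rational $H^1$ of $\mathcal M_{3,r}$. By (L3) in degrees $1$ and $2$,
$$e_sH^1(\mathcal M_{3,r},R/\ell^t)=0\quad\text{for all }t.\tag{4.1}$$

### Integral models

Choose $\mathbb C\cong\overline{\mathbb Q}_p$ so that $\iota$ induces $\mathfrak q$. Choose one prime of $E$ above each $p$-adic prime of $F$, including $w$. These primes define a CM type. Consider the PEL datum on $W$ with signature $(1,2)$ at the embedding of this type above $\iota$, and $(0,3)$ at the others.

At sufficiently small level away from $p$, this gives a smooth moduli scheme $\mathcal X$ of relative dimension two over $W(\overline{\mathbb F}_p)$ [Ko]. It is projective if $F\neq\mathbb Q$. The $w$-part $\mathcal G$ of the universal $p$-divisible group is a one-dimensional $\mathfrak o$-module of height three, and it controls all deformations. The parts at the other chosen primes are étale. So we may impose any level at those primes by replacing $\mathcal X$ with a finite étale cover.

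Let $\mathcal X_r\to\mathcal X$ be the finite scheme of Drinfeld bases of $\mathcal G[\varpi^r]$. The ball quotient by the corresponding principal congruence subgroup of $H(F)$ is a component of $\mathcal X_r(\mathbb C)$, stable under $\mathrm{SL}_3(\mathfrak o)$.

The special fibre $\overline{\mathcal X}$ is the union of the strata $S_1,S_2,S_3$ on which the formal part of $\mathcal G$ has height $1,2,3$. These are its Ekedahl–Oort strata, and they are smooth of dimensions $2,1,0$. The Ekedahl–Oort strata of the minimal compactification are affine [GK], and the cusps are ordinary. So $S_2$ is affine, as is the union $S_1^*$ of $S_1$ with the cusps.

Let $\mathcal P$ be the direct image on $\overline{\mathcal X}$ of the nearby cycles of $\mathcal X_r$ with coefficients $\mathbb Z/\ell^t$, with scalars extended to $R/\ell^t$. It has the following properties.

* Its hypercohomology is $H^*(\mathcal X_r(\mathbb C),R/\ell^t)$. This is proper base change if $F\neq\mathbb Q$, and is proved in [LS] if $F=\mathbb Q$.
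* Its cohomology sheaves are locally constant on each $S_h$.
* The stalk of $\mathcal H^i(\mathcal P)$ on $S_h$ is induced to $\mathrm{GL}_3(\mathfrak o/\varpi^r)$ from the stabilizer of a surjection onto $(\mathfrak o/\varpi^r)^{3-h}$. The stabilizer acts on $H^i(\mathcal M_{h,r},R/\ell^t)$ through its quotient $\mathrm{GL}_h$.

The last two statements are in [HT, Chapters III, IV]. They are consequences of the theorems of Serre–Tate and Berkovich, and do not depend on the particular global datum used there. See [Ma] for general PEL data.

*Proof of Proposition 4.1.* By (P1) we may shrink $K^{\mathfrak q}$. It is then enough to prove $H^1(\overline{\mathcal X},\mathcal Q)=0$ for the direct summand $\mathcal Q=e_s\mathcal P$.

On $S_2$, the stalk of $\mathcal H^0(\mathcal P)$ is spanned by vectors fixed by stabilizers of covectors in $\mathrm{SL}_3(\mathfrak o)$, by (L1). So $\mathcal H^0(\mathcal Q)$ vanishes there, by Lemma 4.2. As $S_2$ is an affine curve,
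$$H^1_c(S_2,\mathcal Q)=H^0_c(S_2,\mathcal H^1(\mathcal Q))=0.$$
Also $H^1(S_3,\mathcal Q)=0$, by (4.1). Hence $H^1(S_2\cup S_3,\mathcal Q)=0$.

It follows that $H^1(\overline{\mathcal X},\mathcal Q)$ is a quotient of $H^1_c(S_1^*,Rj_*\mathcal Q)$, where $j:S_1\to S_1^*$ is the inclusion. For a local system $\mathcal F$ on $S_1$, the group $H^i_c(S_1^*,Rj_*\mathcal F)$ is dual to $H^{4-i}(S_1^*,j_!\mathcal F^\vee)$. This vanishes for $i<2$ by Artin's theorem. Apply this to the cohomology sheaves of $\mathcal Q$. ∎

## 5. Restriction to unitary subgroups

After scaling the form, fix $u\in V$ with $\langle u,u\rangle=1$. Let $G_u$ be its stabilizer.

Let $E\subset D$ be a quadratic étale subalgebra. Let $W\subset V$ be a free $E$-submodule on which the form is $E$-valued and nondegenerate. We regard $\mathrm{SU}(W)$ as a subgroup of $G$, acting $D$-linearly on $WD$ and trivially on its orthogonal complement. We use the same convention over completions of $F$.

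At $\mathfrak q$, fix a split subalgebra $E_0\subset D_{\mathfrak q}$ and an orthonormal triple $u,u_2,u_3$. Let $W_0$ be its $E_0$-span. In a suitable symplectic basis, $\mathrm{SU}(W_0)$ is the subgroup $\mathrm{SL}_3(k)\subset\mathsf G$ of Section 3.

### Moving a vector

For $\gamma\in G$, write $\gamma u=ua+y$ with $y\perp u$. Call $\gamma$ *regular* if $E=F[a]$ is quadratic étale and $\langle y,y\rangle\ne0$. In that case there is a unique $\delta_0(\gamma)\in\mathrm{SU}(uE+yE)$ sending $u$ to $\gamma u$. It sends $y$ to $-u\langle y,y\rangle+y\bar a$, so it depends continuously on $\gamma$.

**Lemma 5.1.** *Let $v\nmid6$ be a prime at which $D$ splits, with maximal order $\mathfrak D$. Let $\mathcal L\subset V_v$ be a self-dual $\mathfrak D$-lattice containing $u$. Let $\gamma\in G(F_v)$ be regular and preserve $\mathcal L$.*

*(a) There is $z\in\mathcal L\cap u^\perp$ with $\langle z,z\rangle=1$, $\langle z,y\rangle\in E$ and $1-\langle z,y\rangle\in\mathfrak D^\times$.*

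*(b) If $W$ contains $u$, $y$ and such a $z$, then some element of $\mathrm{SU}(W)$ preserves $\mathcal L$ and sends $u$ to $\gamma u$.*

*Proof.* (a) Put $\mathcal L'=\mathcal L\cap u^\perp$. The left ideal $\langle\mathcal L',y\rangle$ equals $\mathfrak Dx$ for some $x\in D_v^\times$. Then $y_0=yx^{-1}$ lies in $\mathcal L'$, and $\langle\mathcal L',y_0\rangle=\mathfrak D$. If $\langle y_0,y_0\rangle$ is a unit, take $z\perp y_0$ of norm one, using $n\ge2$.

Otherwise choose $b\in Ex^{-1}\cap\mathfrak D$ which is nonzero modulo $v$. The reduced norm of $1-\lambda bx$ has degree at most two in $\lambda$ and constant term $1$. The residue field has at least five elements. So after multiplying $b$ by a scalar unit, $1-bx$ is invertible in $\mathfrak D$.

Choose $z_0\in\mathcal L'$ with $\langle z_0,y_0\rangle=b$. The reduction modulo $v$ of the affine space $\{z\in\mathcal L':\langle z,y_0\rangle=b\}$ contains all $z_0+y_0c$ with $c\in\mathfrak D$. On these vectors the norm is $\langle z_0,z_0\rangle+\mathrm{tr}(bc)$, a nonconstant affine function of $c$. Hensel's lemma gives a point $z$ of this affine space with norm $1$.

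(b) Let $x,x'\in W\cap\mathcal L$ have norm one, with $c=1-\langle x',x\rangle\in\mathfrak D^\times$. The map
$$w\longmapsto w-(x-x')c^{-1}\langle x-x',w\rangle$$
is an isometry of $\mathcal L$ which sends $x$ to $x'$. It preserves $W$ and has determinant $-\bar c/c$ there.

Apply this to $(u,z)$ and then to $(z,\gamma u)$. The composite sends $u$ to $\gamma u$, and its determinant is a norm one element $\lambda\in E\cap\mathfrak D^\times$. Precompose with $w\mapsto w+z(\lambda^{-1}-1)\langle z,w\rangle$, which fixes $u$ and preserves $\mathcal L$. ∎

**Proposition 5.2.** *Let $K=\prod K_v\subset G(\mathbb A_f)$ be a compact open subgroup. There is a nonempty open set $\Omega\subset K$ such that every $\gamma\in G(F)\cap\Omega$ can be written as*
$$\gamma=\delta\eta,\qquad \delta\in H(F)\cap K,\quad\eta\in G_u(F)\cap K.$$
*Here $H=\mathrm{SU}(W)$ depends on $\gamma$, satisfies the hypotheses of Section 4, and has $H(k)$ conjugate to $\mathrm{SU}(W_0)$ under $K_{\mathfrak q}$.*

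*Proof.* Choose a finite set $\Sigma$ of primes containing those above $6p$. Take it so large that for $v\notin\Sigma$, the algebra $D$ splits and $K_v$ is the stabilizer of a self-dual lattice containing $u$.

For $v\in\Sigma$, choose a quadratic étale algebra $E'_v\subset D_v$, split if $v\mid p$, and a vector $u_v\perp u$ of nonzero norm. At $\mathfrak q$ take $E_0$ and $u_2$. Choose a regular element
$$\gamma_v\in K_v\cap\mathrm{SU}(uE'_v+u_vE'_v).$$
Then $\delta_0(\gamma_v)=\gamma_v$. Let $\Omega_v\subset K_v$ be a neighbourhood of $\gamma_v$ on which $\gamma$ is regular, $\delta_0(\gamma)\in K_v$, and $F_v[a]\cong E'_v$. For $v\notin\Sigma$ put $\Omega_v=K_v$.

We shrink $\Omega_{\mathfrak q}$ once more. If $\gamma$ is near $\gamma_{\mathfrak q}$, then $k[a]=dE_0d^{-1}$ with $d$ near $1$, and there are vectors $z'\perp u,y$ near $u_3$. The orthogonal triple $(ud,yd,z'd)$ is near $(u,y(\gamma_{\mathfrak q}),u_3)$. After rescaling by scalars near $1$, the two triples have the same norms. By Witt's theorem and openness of the orbit map, they then differ by an element of $K_{\mathfrak q}$. So for a nonempty open set of $z'$, the special unitary group of the $k[a]$-span of $u,y,z'$ is $K_{\mathfrak q}$-conjugate to $\mathrm{SU}(W_0)$.

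Put $\Omega=\prod\Omega_v$, and let $\gamma\in G(F)\cap\Omega$. Then $E=F[a]$ is a CM field, split above $p$. The set $T$ of primes with $\delta_0(\gamma)\notin K_v$ is finite and disjoint from $\Sigma$. Consider the $F$-vector space
$$\{z\in u^\perp:\langle z,y\rangle\in E\}=yE\oplus(uD+yD)^\perp,$$
and write $z'$ for the second component of $z$. By weak approximation we can choose $z$ in this space so that:

* at $\iota$, the norms of $z'$ and $y$ have opposite signs;
* at $\mathfrak q$, the vector $z'$ lies in the open set just described;
* at each $v\in T$, the vector $z$ is so close to one given by Lemma 5.1(a) that an $F_v$-multiple of $z$ has the same properties.

Put $W=uE+yE+z'E$ and $H=\mathrm{SU}(W)$. This group has the required properties.

At every prime $v$ there is $\delta_v\in H(F_v)\cap K_v$ with $\delta_vu=\gamma u$. Use Lemma 5.1(b) for $v\in T$, and $\delta_0(\gamma)$ elsewhere. The stabilizer $H_u$ is a special unitary group of signature $(1,1)$ at $\iota$, so it has strong approximation. Approximating $(\delta_0(\gamma)^{-1}\delta_v)_v\in H_u(\mathbb A_f)$, we find $\delta\in H(F)\cap K$ with $\delta u=\gamma u$. Take $\eta=\delta^{-1}\gamma$. ∎

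### The cohomology of $G$ is small

**Theorem 5.3.** *The representations $\Pi(G)$ and $\Pi(G;K^{\mathfrak q})$ of $G(k)$ are small.*

*Proof.* By Lemma 3.2 and (P1), it suffices to show that $e\Pi(G)=0$ for $e=e_s$.

We first show that restriction $e\Pi(G)\to\Pi(G_u)$ is injective. Represent an element of the kernel by $f\in e\Pi(G;K^{\mathfrak q})$. After shrinking the level, $f$ is a homomorphism on $G(F)\cap K$ which vanishes on $G_u(F)\cap K$. Here $K=\prod K_v$ and $K_{\mathfrak q}$ is pro-$p$.

Let $H$ be as in Proposition 5.2, with $H(k)=\kappa\,\mathrm{SU}(W_0)\kappa^{-1}$ and $\kappa\in K_{\mathfrak q}$. Since $\kappa$ fixes $f$, the idempotent $\kappa e\kappa^{-1}$ fixes $f$, and hence its restriction to $H$. By Proposition 4.1 and (P2), $f$ vanishes on all of $H(F)\cap K$.

Proposition 5.2 now shows that $f$ vanishes on $G(F)\cap\Omega$. By strong approximation this set contains a coset of a congruence subgroup. So $f=0$ in $\Pi(G)$, which proves injectivity.

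Now let $f\in e\Pi(G)$. The isometry group of the line $uD$ commutes with $G_u$. By weak approximation it has a rational point $\sigma\ne1$ whose component $\sigma_{\mathfrak q}$ fixes $f$. For $g\in G(\mathbb A_f^{\mathfrak q})$, the classes $gf$ and $\sigma gf=\sigma^{\mathfrak q}gf$ both lie in $e\Pi(G)$. They have the same restriction to $G_u$, so they are equal.

Thus $f$ is fixed by the normal closure of $\sigma^{\mathfrak q}$. As $\sigma$ is not central, this closure contains $G(F_{\mathfrak p})$ for any split $\mathfrak p\neq\mathfrak q$. By Lemma 2.1 and extension of scalars, $f$ is fixed by $G(k)$. Since $\chi_s\ne1$, we get $f=ef=0$. ∎

**Corollary 5.4.** *The group $\Pi(G,\mathbb Q/\mathbb Z)$ is killed by $4$. Hence, for each congruence subgroup $\Delta$ with closure $\overline\Delta\subset G(\mathbb A_f)$, the kernel of the surjection $H_1(\Delta,\mathbb Z)\to\overline\Delta{}^{\,\mathrm{ab}}$ is killed by $4$.*

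*Proof.* Given $\ell$, choose a good $\mathfrak q\nmid\ell$. By Theorem 5.3 and Lemma 3.3, $G(k)$ fixes twice any $\ell$-primary class. Apply Lemma 2.1. The kernel in the second statement is the image of $\mathcal C$. ∎

## 6. Classes from characteristic two

**Proposition 6.1.** *If $D=(-1,-1)_F$, then $G(\mathbb A_f)$ acts nontrivially on $\Pi(G,\mathbb Q/\mathbb Z)$.*

### A line bundle of index one

Let $Y$ be the supersingular elliptic curve over $\mathbb F=\overline{\mathbb F}_2$. Then $\mathfrak O=\mathrm{End}(Y)$ is a maximal order in $D_0=(-1,-1)_{\mathbb Q}$. Put $d=[F:\mathbb Q]$ and $g=md$. Regard $V$ as a $D_0$-space with the Hermitian form $h=\mathrm{Tr}_{F/\mathbb Q}\langle\cdot,\cdot\rangle$, which has signature $(g-1,1)$.

Choose a $D$-line in $V$ which is negative at $\iota$. Let $\rho\in G(F)$ act by $-1$ on this line and by $1$ on its complement. Choose an orthogonal $D_0$-basis of $V$ whose first $d$ vectors span the line. After scaling and reordering,
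$$h=\mathrm{diag}(b_1,\dots,b_g),\qquad b_j\in4\mathbb Z,\qquad b_1<0<b_2,\dots,b_g.$$
The congruence subgroup $\Delta=G(F)\cap\mathrm{GL}_g(\mathfrak O)$ contains $\rho$ and acts on $A=Y^g$. Put
$$\mathscr L=\mathcal O(b_1[0])\boxtimes\dots\boxtimes\mathcal O(b_g[0]).$$

The homomorphism $A\to A^\vee$ attached to $\mathscr L$ has matrix $h$. So for $\gamma\in\Delta$, the symmetric bundles $\gamma^*\mathscr L$ and $\mathscr L$ differ by a point of $A^\vee[2](\mathbb F)$ [Mu, §8]. This group is zero. Normalizing at the origin, we obtain an action of $\Delta$ on the pair $(A,\mathscr L)$.

We have $H^0(A,\mathscr L)=0$. Put $M=H^1(A,\mathscr L)$. For $x\in A(\mathbb F)$ with ideal sheaf $\mathfrak m_x$, there is an exact sequence
$$0\to\mathscr L|_x\to M_x\to M\to0,\qquad M_x=H^1(A,\mathscr L\otimes\mathfrak m_x).\tag{6.1}$$
It is equivariant for the stabilizer of $x$. Let $\Delta_x\subset\Delta$ be the subgroup fixing $x$ and acting trivially on $M$ and $\mathscr L|_x$. Its action on $M_x$ is a homomorphism
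$$f_x:\Delta_x\to\mathrm{Hom}(M,\mathscr L|_x).$$
All these actions have finite image, because finitely generated linear groups over $\mathbb F$ are finite.

**Lemma 6.2.** *The group $\Delta_x$ is a congruence subgroup.*

*Proof.* The point $x$ is torsion. So some congruence subgroup fixes $x$ and acts trivially on the finite group scheme $\prod Y[b_j]$. The theta group of $\mathscr L$ is a central extension of this scheme by $\mathbb G_m$. Each element of the congruence subgroup acts on the theta group through a character of $\prod Y[b_j]$. These characters form a group of odd order, since $Y$ is supersingular.

By the Künneth formula and Serre duality, $M$ is an irreducible representation of the theta group [MB, Chapter V]. So the elements with trivial character act on $M$ by scalars. Finite subgroups of $\mathbb F^\times$ have odd order.

The image of our congruence subgroup in $\mathrm{GL}(M)\times\mathrm{GL}(\mathscr L|_x)$ is therefore solvable of odd order. By Corollary 5.4, $\mathcal C$ has no nontrivial quotient of this kind. Hence the kernel is a congruence subgroup. ∎

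Let $A'=\{0\}^d\times Y^{g-d}$, which $\rho$ fixes pointwise. For $x\in A'(\mathbb F)$, the involution $\rho$ acts trivially on $\mathscr L|_x$, as the characteristic is two. Define
$$\varphi_x:M^\rho\to\mathscr L|_x,\qquad\varphi_x(w)=(\rho-1)\tilde w,$$
where $\tilde w\in M_x$ is any lift of $w$.

**Lemma 6.3.** *The kernel of $\varphi_x$ determines $x\in A'(\mathbb F)$.*

*Proof.* Put $b=|b_1|$. For the first factor $Y$ and the point $0$, the analogue of (6.1) is dual to
$$0\to H^0(Y,\mathcal O(b[0]))\to H^0(Y,\mathcal O((b+1)[0]))\to\mathbb F\to0.$$
This has no splitting invariant under $-1$, since even functions have poles of even order at $0$. A module over $\mathbb F[\mathbb Z/2]$ is a sum of trivial and free modules. So there is an invariant $w_1\in H^1(Y,\mathcal O(b_1[0]))$ whose lift $\tilde w_1$ is not invariant.

For $2\le j\le d$, choose an invariant section $\theta_j$ of $\mathcal O(b_j[0])$ not vanishing at $0$. A power of the even Weierstrass coordinate will do. Let $\theta\in H^0(A',\mathscr L|_{A'})$. Multiplication by $\theta_2\cdots\theta_d\theta$ maps the sequence for $Y$ to (6.1). It follows that
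$$\varphi_x(w_1\otimes\theta_2\otimes\dots\otimes\theta_d\otimes\theta)=0\iff\theta(x)=0.$$
Since $\mathscr L|_{A'}$ is very ample, this determines $x$. ∎

*Proof of Proposition 6.1.* Suppose that the action is trivial. Then $\Pi(G,\mathbb Q/\mathbb Z)$ is finite, by Lemma 2.1. Choose a normal subgroup $\Delta'\subset\Delta$ of finite index which acts trivially on $M$ and lies in the kernel of a representative of each class. Then each $f_x$ vanishes on the intersection of $\Delta'$ with some congruence subgroup.

The closure of $\Delta'$ in $G(\mathbb A_f)$ is open. For a large odd prime $p'$, it thus contains the central element equal to $-1$ at the primes above $p'$ and to $1$ elsewhere. Take $x\in A'(\mathbb F)$ of order $p'$, and take $\delta\in\Delta'$ very close to this central element.

Then $\delta x=-x$. The commutator $\rho^{-1}\delta^{-1}\rho\delta$ lies in $\Delta'$ and is as close to $1$ in $G(\mathbb A_f)$ as we wish. So it lies in $\Delta_x$, by Lemma 6.2, and in the kernel of $f_x$. Therefore $\delta^{-1}\rho\delta$ and $\rho$ act in the same way on $M_x$.

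Hence $\delta:M_x\to M_{-x}$ commutes with $\rho$ and induces the identity on $M$. This gives $\ker\varphi_x=\ker\varphi_{-x}$, contradicting Lemma 6.3. ∎

## 7. Proof of the main theorem

*Proof of Theorem 1.1.* (a) By Corollary 5.4, the odd part of $H_1(\Gamma(\mathfrak q^r),\mathbb Z)$ is the odd part of $(K_r\times K^{\mathfrak q})^{\mathrm{ab}}$. As $p$ is odd, $\mathfrak{sp}_{2m}(\mathbb F_q)$ is perfect. So $K_r^{\mathrm{ab}}=K_r/K_{2r}$, which has order $q^{r\dim G}$. The order of the odd part is therefore a constant times $q^{r\dim G}$.

For the $2$-part, take $\ell=2$ and $\pi=\Pi(G;K^{\mathfrak q})$. By (P2), the $2$-part has order $2^{\operatorname{len}\pi^{K_r}}$. The representation $\pi$ is small by Theorem 5.3, and Proposition 3.4 gives the formula.

(b) By Proposition 6.1, some class $f\in\Pi(G,\mathbb Q/\mathbb Z)$ is not fixed by $G(\mathbb A_f)$. It is $2$-primary by Corollary 5.4. By Lemma 2.1, it is not fixed by $G(F_{\mathfrak q})$ for any good $\mathfrak q$.

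Let $\Gamma_0$ be a congruence subgroup on which $f$ is defined. If $\Gamma\subset\Gamma_0$, then $f$ comes from $\pi$, so $\mathsf G$ acts nontrivially on $\pi$. Lemma 3.3 gives $\mu_0+\mu_1>0$. By (a),
$$\log|H_1(\Gamma(\mathfrak q^r),\mathbb Z)|\asymp q^{mr}.$$
Finally, $\mathrm{vol}(X(\mathfrak q^r))\asymp q^{rm(2m+1)}$ and $2m+1=2n+3$. ∎

*Proof of Theorem 1.2.* Let $N$ be the norm of $\mathfrak n$, and put $Q=\Gamma/\Gamma(\mathfrak n)$. Then $|Q|\asymp N^{m(2m+1)}$. By Corollary 5.4, the odd part of $H_1(\Gamma(\mathfrak n),\mathbb Z)$ has order $O(N^{\dim G})$, and the $2$-part has bounded exponent. It remains to bound the number of generators of the $2$-part.

Take $\ell=2$, and let $\mathfrak q^r$ divide $\mathfrak n$ exactly. The group $U(\mathfrak o/\varpi^r)$ has $q^{rm(m+1)/2}$ characters. Exactly $q^{rm}$ of them come from symmetric matrices of rank at most one. By Theorem 5.3 and (P2), only these occur in $H^1(\Gamma(\mathfrak n),\Lambda)$.

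Let $\varepsilon\in R[Q]$ be the product over $\mathfrak q\mid\mathfrak n$ of the projectors onto these characters. By Shapiro's lemma,
$$H^1(\Gamma(\mathfrak n),\Lambda)=H^1\big(\Gamma,\varepsilon\,\mathrm{Map}(Q,\Lambda)\big).$$
The coefficient module is a sum of $|Q|N^{-m(m-1)/2}$ copies of $\Lambda$. Since $\Gamma$ is finitely generated, the $2$-part of $H_1(\Gamma(\mathfrak n),\mathbb Z)$ has $O(|Q|N^{-m(m-1)/2})$ generators. The theorem follows, because
$$\frac{m(m-1)/2}{m(2m+1)}=\frac n{4n+6}.\qquad∎$$
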